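\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheor\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
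\newcommand{\B}{\mathbb{B}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\kb}{\overline{k}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title{On chromatic splitting at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hopkins' chromatic splitting conjecture predicts the $K(t)$-localization of the $K(h)$-local sphere. The prediction can fail at small primes, and no general replacement has been known. We prove a formula that holds for every prime and all $0<t<h$. It expresses $L_{K(t)}\SS_{K(h)}$ as the homotopy fixed points of $\G_t\times\GL_{h-t}(\Z_p)$ on a tensor product of two ring spectra, whose homotopy groups we compute. The first factor contributes an exterior algebra on $(h-t)(t-1)$ generators. The second is built from $2^{h-t}$ representations induced from parabolic subgroups.

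The main step identifies the cohomology of the Morava stabilizer group acting on an uncompleted Igusa tower in characteristic $p$ with the local cohomology of Drinfeld's symmetric space, in characteristic $0$, near a point of its boundary.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix a prime $p$. Chromatic homotopy theory assembles the sphere spectrum from its localizations $\SS_{K(h)}$. The attachment of the $h$th piece to the earlier ones is recorded by the iterated localizations $L_{K(t)}\SS_{K(h)}$ for $t<h$. Hopkins' \emph{chromatic splitting conjecture} \cite{Hovey} predicts that such a localization is a sum of $2^{h-t}$ shifted copies of $\SS_{K(t)}$. They are indexed by the monomials of an exterior algebra on generators of degrees $-1,-3,\dots,1-2(h-t)$.

For $t=0$ the prediction holds at all primes \cite{BSSW}. For $t>0$ it depends on the prime. It holds when $h=2$ and $p$ is odd, but Beaudry--Goerss--Henn \cite{BGH} found two additional Moore spectra when $h=p=2$. Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou \cite{BMRSSWZ} showed that the predicted spectrum is a retract when $t=h-1$ and $p-1\nmid h-1$. For the remaining primes they isolated a possible obstruction, the Heyer--Jacquet module. For $p>h+1$, the predicted pieces occur as the layers of a filtration \cite{OAIfilt}. On the other hand, even the weak form of the conjecture fails at certain heights near $p$ \cite{OAIweak,BS}.

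As is pointed out in \cite[\S5.1]{BMRSSWZ}, there has not been even a conjectural answer covering all heights and primes. This paper gives such an answer for every $L_{K(t)}\SS_{K(h)}$ with $0<t<h$, and proves it.

\subsection{Main results}

Put $r=h-t$ and $k=\F_{p^{ht}}$. Let $\Gamma_h$ and $\Gamma_t$ be the Honda formal groups, with automorphism groups $G=\overline{\G}_h$ and $\overline{\G}_t$. We take $E_h$ over $k$ and $E_t$ over $\kb$, with extended stabilizer groups
\[
\G_h=G\rtimes\Gal(k/\F_p),\qquad \G_t=\overline{\G}_t\rtimes\Gal(\kb/\F_p).
\]
Let $V=\Z_p^r$, $K_r=\GL(V)$ and $H=\G_t\times K_r$.

The height $t$ stratum of the Lubin--Tate deformation space of $\Gamma_h$ has coordinate ring $B=k[[u_t,\dots,u_{h-1}]][u_t^{-1}]$. Over $B$, the universal $p$-divisible group $\cG$ has a connected part of height $t$ and an \'etale part of height $r$. The \emph{Igusa tower} $B_\infty$ is the ind-\'etale $B$-algebra classifying isomorphisms of these two parts with $\Gamma_t$ and $V\otimes\Q_p/\Z_p$. Form the quotient
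\[
X=[\Spec(B_\infty\otimes_k\kb)/G],
\]
as defined in \S\ref{ssec:cochains}. The group $H$ acts on $X$.

Our formula involves two $K(t)$-local $E_t$-algebras. One is the ring $C^*(X;E_t)$ of \'etale cochains on $X$. The other is
\[
Y=\Tot\Bigl([a]\mapsto L_{K(t)}\colim_m E_t^{(BA_m)^a}\Bigr),\qquad A_m=\Hom(V,\Z/p^m),
\]
where the cosimplicial structure comes from the bar construction on the groups $BA_m$. Write $\Gamma_t^{\mathrm{un}}$ for the universal deformation of $\Gamma_t$. Its Cartier dual has dimension $t-1$.

\begin{thmx}\label{thm:A}
Let $p$ be any prime and let $0<t<h$. There is an equivalence of $\mathbb{E}_\infty$-rings
\[
L_{K(t)}\SS_{K(h)}\simeq\bigl(Y\hot_{E_t}C^*(X;E_t)\bigr)^{hH}.
\]
The homotopy groups of $Y\hot_{E_t}C^*(X;E_t)$ have a finite $H$-stable filtration whose associated graded is the $I_t$-adic completion of
\[
\bigoplus_{b,q}\Sigma^{-b-q}\,\Lambda^b\bigl(\Lie(\Gamma_t^{\mathrm{un}})^\vee\otimes_{\Z_p}V\bigr)\otimes_{\pi_0E_t}\pi_*E_t\otimes_{\Z_p}H^q(X,\Z_p).
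\]
\end{thmx}

Throughout, $\Lie(\Gamma)^\vee$ or $\Lie\Gamma^\vee$ denotes the Lie algebra of the Cartier dual of $\Gamma$.

It remains to describe the cohomology of $X$. A subset $I\subset\{1,\dots,h-1\}$ cuts the interval $[0,h]$ into consecutive pieces, of lengths $n_1,\dots,n_{|I|+1}$. Put
\begin{equation}\label{eq:dI}
d_I=2(h-n_1)+\sum_{a<b}n_an_b-|I|.
\end{equation}
Suppose that $I\subset\{t,\dots,h-1\}$. Let $P_I\subset K_r$ be the block upper triangular subgroup with block sizes $n_1-t,n_2,\dots,n_{|I|+1}$. Define a character
\[
\chi_I=\prod_{a<b}\delta_a^{\,n_b}\delta_b^{-n_a}\colon\ \overline{\G}_t\times P_I\to\F_p^\times.
\]
Here $\delta_a$ is the determinant of the $a$th block for $a\geq2$, and $\delta_1$ is the determinant of the first block times the reduced norm of $\overline{\G}_t$. Finally, let $F$ be the unramified extension of $\Q_p$ of degree $t$, so that $\OO_F^\times\subset\overline{\G}_t$.

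\begin{thmx}\label{thm:B}
The groups $H^q(X,\Z_p)$ are torsion-free. As a representation of $\OO_F^\times\times K_r$, the group $H^q(X,\F_p)$ has a finite filtration whose graded pieces are the smooth inductions
\[
\Ind_{P_I}^{K_r}\chi_I,\qquad I\subset\{t,\dots,h-1\},\quad d_I=q,
\]
each occurring once.
\end{thmx}

Since $\overline{\G}_t$ is an extension of $\F_{p^t}^\times$ by a pro-$p$ group, the action of $\OO_F^\times$ determines the composition factors under $\overline{\G}_t$. Shapiro's lemma now reduces the Morava $K$-theory of $\SS_{K(h)}$ to the cohomology of parabolic subgroups with finite-dimensional coefficients. Write $K(t)=E_t/I_t$.

\begin{corx}\label{cor:C}
The descent spectral sequence for $K(t)_*\SS_{K(h)}$ has $E_2^{s,*}=M^s\otimes_{\kb}K(t)_*$, where $M^s$ is the abutment of a spectral sequence with initial term
\[
\bigoplus_{I\subset\{t,\dots,h-1\}}\ \bigoplus_{b=0}^{r(t-1)}H^{s-b-d_I}_{\mathrm{cts}}\bigl(P_I,\ \Lambda^b(\Lie\Gamma_t^\vee\otimes V)\otimes\chi_I\bigr).
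\]
\end{corx}

The summand with $I=\emptyset$ and $b=0$ is the cohomology of $\GL_{h-t}(\Z_p)$. At large primes it is Hopkins' exterior algebra. The other summands are the corrections needed in general. In coheight one, the subset $I=\{t\}$ gives the Heyer--Jacquet module. We discuss examples in \S\ref{ssec:examples}.

\begin{rmk}
We do not solve the extension problems in Theorem \ref{thm:B}, and we identify the characters $\chi_I$ only modulo $p$. Nor do we run the spectral sequences of Corollary \ref{cor:C}, or describe how different values of $t$ are glued inside $L_{h-1}\SS_{K(h)}$.
\end{rmk}

\subsection{Overview of the proof and main algebraic result}

Theorem \ref{thm:A} is deduced from the following calculation.

\begin{thmx}\label{thm:D}
There is an $H$-equivariant isomorphism of graded rings
\[
H^*(G,B_\infty\otimes_k\kb)\cong\Lambda^*(\Lie\Gamma_t^\vee\otimes V)\otimes_{\F_p}H^*(X,\F_p),
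\]
where the exterior algebra is taken over $\kb$ and its generators have degree $1$.
\end{thmx}

The perfection $J$ of $B_\infty$ is a torsor over $B_\infty$ under an infinitesimal group scheme $N$, whose cohomology is the exterior algebra above. So it is enough to show that $H^*(G,J)$ is spanned, over $\kb$, by \'etale cohomology classes, because $N$ acts trivially on those.

The difficulty is that perfectoid geometry in characteristic $p$ sees a \emph{completion} of $J$. This is the obstacle met in \cite{BMRSSWZ}. We avoid it by passing to characteristic $0$.

Let $\cH\subset\PP^{h-1}$ be Drinfeld's symmetric space over $\mathbb{C}_p$. A lift of $\Gamma_t\oplus(V\otimes\Q_p/\Z_p)$ determines a point $x$ in the boundary of $\cH$. Let $O_c$ be the ball of radius $|p|^c$ about $x$, and let $K_c\subset\GL_h(\Z_p)$ be the congruence subgroup of level $p^c$.

\begin{thmx}\label{thm:E}
The natural map $H^*(X,\F_p)\otimes\kb\to H^*(G,J\otimes_k\kb)$ is an isomorphism. For every $a\geq1$ there is an $\OO_F^\times\times K_r$-equivariant isomorphism
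\[
H^*(X,\Z/p^a)\cong\colim_c H^*\bigl([(O_c\cap\cH)/K_c],\Z/p^a\bigr).
\]
\end{thmx}

The proof compares two generic fibers of the Lubin--Tate ring. For the $p$-adic topology we get a quasi-compact space $\cV$. The fiber over $x$ of its Hodge--Tate period map is the canonical lift of the uncompleted ring $J$. This follows the argument of Caraiani--Scholze for Shimura varieties \cite{CS}. For the maximal-adic topology we get the open ball, whose quotient by $G$ is $[\cH/\GL_h(\Z_p)]$ by Faltings' isomorphism.

The two spaces have almost the same $\OO^+/p$-cohomology. Indeed, the cohomology of $\cV$ is almost finitely presented over the Lubin--Tate ring, by a theorem of Zavyalov \cite{Zav}, and so completion does not change it. We then compute the right side of Theorem \ref{thm:E} by dualizing Orlik's fundamental complex \cite{Orlik}, which goes back to Schneider--Stuhler \cite{SchSt}.

Two further ideas come from the proof in \cite{OAIfin} that $\pi_*\SS_{K(h)}$ is degreewise finitely generated. One is the use of the distribution algebra of $N$. The other is the passage from countability to finiteness in Lemma \ref{lem:baire}. We do not use the results of that paper.

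\subsection{Outline of the paper}

Section \ref{sec:igusa} treats the Igusa tower. Section \ref{sec:boundary} computes the cohomology of $\cH$ near $x$. Section \ref{sec:gaga} compares the two generic fibers. Section \ref{sec:algebra} proves Theorems \ref{thm:B}, \ref{thm:D} and \ref{thm:E}, and Section \ref{sec:topology} proves Theorem \ref{thm:A} and Corollary \ref{cor:C}.

\subsection*{Notation}
\begin{itemize}
\item $W=W(k)$, $R=\pi_0E_h=W[[u_1,\dots,u_{h-1}]]$ and $A=R/p$.
\item $C=\mathbb{C}_p$, with a fixed embedding $W(\kb)\subset\OO_C$ and a fixed trivialization of $\Z_p(1)$. The ring $\OO_C/p$ is countable.
\item The symbol $\approx$ denotes an almost isomorphism with respect to the maximal ideal of $\OO_C$.
\item $C(S,M)$ is the group of continuous functions on a profinite set $S$.
\item $\XX=\Gamma_F\oplus(V\otimes\Q_p/\Z_p)$, a $p$-divisible group over $W$. Here $\Gamma_F$ is the Lubin--Tate group of $(F,p)$, which lifts $\Gamma_t$. The group $\OO_F^\times\times K_r$ acts on $\XX$.
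\end{itemize}

\section{The Igusa tower and its perfection}\label{sec:igusa}

We show that the perfection of the Igusa tower has a moduli description which lifts to characteristic $0$. We then fix our conventions on continuous cochains.

\subsection{The torsor of splittings}

The first lemma says that $\cG$ is a universal deformation at every point of $\Spec A$.

\begin{lemma}\label{lem:versal}
Let $S'\to S$ be a surjection of $W$-algebras with nilpotent kernel, with $p$ nilpotent in $S'$. Let $f\colon R\to S$ be a $W$-algebra map, not necessarily continuous. Then lifts of $f$ to $S'$ correspond bijectively to deformations of $f^*\cG$ to $S'$.
\end{lemma}

\begin{proof}
We may assume that the kernel $\mathfrak a$ has square zero. The $u_i$ form a $p$-basis of $A$. Hence $R/p^a$ is formally smooth over $W/p^a$ for the discrete topology, and its differentials are free on the $du_i$. The lifts of $f$ therefore form a torsor under $\Hom(\Omega^1_R,\mathfrak a)$.

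The deformations of $f^*\cG$ have no automorphisms, and they form a torsor under $\Lie\cG\otimes\Lie\cG^\vee\otimes\mathfrak a$ \cite[\S4]{Illusie}. The map from lifts to deformations is equivariant for the Kodaira--Spencer map. That map is an isomorphism, since it is one at the closed point of $\Spec R$.
\end{proof}

Let $\Spec J$ be the scheme over $A$ of isomorphisms $\cG\cong\XX_k$. Passing to connected and \'etale parts gives a map $B_\infty\to J$. It identifies $\Spec J$ with the scheme of splittings of the sequence
\[
0\to\Gamma_t\to\cG\to V\otimes\Q_p/\Z_p\to0
\]
over $B_\infty$. So $\Spec J$ is a torsor over $B_\infty$ under the affine group scheme
\[
N=\Hom(V\otimes\Q_p/\Z_p,\Gamma_t)=\lim_m\Gamma_t[p^m]^r.
\]

\begin{proposition}\label{prop:perfect}\leavevmode
\begin{enumerate}
\item The ring $J$ is the perfection of $B_\infty$.
\item On $W$-algebras $S$ in which $p$ is nilpotent, $\Spf W(J)$ represents the functor of pairs consisting of a $W$-algebra map $f\colon R\to S$ and an isomorphism $f^*\cG\cong\XX_S$.
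\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\Spec J_m$ be the $\Gamma_t[p^m]^r$-torsor of splittings of $\cG[p^m]$. The relative Frobenius $\cG\to\cG^{(p^{tm})}$ has kernel $\Gamma_t[p^m]$. So the image of $\cG[p^m]$ splits $\cG^{(p^{tm})}[p^m]$. This defines maps
\[
\Spec B_\infty^{1/p^{tm}}\to\Spec J_m
\]
over $B_\infty$, compatible as $m$ varies. Both sides are finite flat of degree $p^{tmr}$, with local geometric fibers. It is therefore enough to check injectivity on tangent vectors to these fibers.

Let $\kappa$ be algebraically closed. By Lemma \ref{lem:versal}, a nonzero tangent vector of the source gives a nontrivial deformation to $\kappa[\epsilon]$ of the split extension of $(\Q_p/\Z_p)^r$ by $\Gamma_t$. Such a deformation is the pushout of $\Z^r\to\Z[1/p]^r$ along a nonzero $y\in\Gamma_t(\kappa[\epsilon])^r$.

The $p^m$-torsion points lifting the standard generators are then given by solutions of $p^mz=y$, up to sign. On $\Gamma_t$, multiplication by $p^m$ is the $p^{tm}$-power Frobenius. So the resulting splitting differs from the constant one by $\pm y\neq0$.

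(2) By Lemma \ref{lem:versal}, the functor of pairs has the same value on $S$ as on $S/p$. That value is the set of $k$-algebra maps $J\to S/p$. As $J$ is perfect, these are the $W$-algebra maps $W(J)\to S$.
\end{proof}

\begin{lemma}\label{lem:N}
We have $H^*(N,k)=\Lambda^*(\Lie\Gamma_t^\vee\otimes V)$. The same formula holds for any deformation of $\Gamma_t$ to an Artinian local ring.
\end{lemma}

\begin{proof}
Representations of $N$ are discrete modules over the ring of functions on its Cartier dual $\Gamma_t^\vee\otimes V$. The identity component of the latter is a formal Lie group of dimension $r(t-1)$. The Koszul complex of its coordinates computes the Ext groups of the trivial module.
\end{proof}

\subsection{Continuous cochains}\label{ssec:cochains}

The action of $G$ on the pair $(A,\cG)$ makes
\[
B_\infty^q=B_\infty\otimes_AC(G^q,A),\qquad J^q=J\otimes_AC(G^q,A)
\]
into cosimplicial rings. Their cohomology groups are what we denote by $H^*(G,B_\infty)$ and $H^*(G,J)$. We define $X$ to be the simplicial scheme $\Spec(B_\infty^\bullet\otimes_k\kb)$. The map $A\to C(G^q,A)$ is relatively perfect, so $J^q$ is the perfection of $B_\infty^q$.

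We will compare $J^\bullet$ with a version over $\OO_C$. Put
\[
S^q=C(G^q,\OO_C[[u_1,\dots,u_{h-1}]]),\qquad S^q/p=C(G^q,\OO_C/p)[[u_1,\dots,u_{h-1}]].
\]

\begin{lemma}\label{lem:baire}
Suppose that $H^s(J\otimes_AS^\bullet/p)$ is almost isomorphic to a countable $\OO_C$-module. Then the map
\[
H^s(G,J)\otimes_k\OO_C/p\to H^s(J\otimes_AS^\bullet/p)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Write $D=\OO_C/p$. The ring $J$ is an increasing union of a sequence of $G$-stable finitely generated $A$-modules $M_i$, on which $G$ acts continuously. Let $\mathfrak m$ be the maximal ideal of $A$. The groups $H^s(G,M_i/\mathfrak m^n)$ are finite, as $G$ is a compact $p$-adic Lie group. Hence $Z_i=H^s(G,M_i)$ is profinite, and
\[
H^s(M_i\otimes_AS^\bullet/p)=\lim_n\bigl(H^s(G,M_i/\mathfrak m^n)\otimes_kD\bigr)=Z_i\hot_kD.
\]
The map in the lemma is $\colim Z_i\otimes D\to\colim Z_i\hot D$.

Choose a $k$-linear functional on $D$ sending $p^{1/2}$ to $1$. It shows that $z\mapsto z\otimes p^{1/2}$ embeds $\colim Z_i$ in $p^{1/2}\colim Z_i\hot D$. The latter is countable by hypothesis.

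So each $Z_i$ is covered by countably many cosets of the closed subgroups $\ker(Z_i\to Z_j)$. By Baire's theorem one of these subgroups is open. Thus each $Z_i$ maps to a later $Z_j$ through a finite quotient, and the two colimits agree.
\end{proof}

\section{The boundary of Drinfeld's symmetric space}\label{sec:boundary}

Let $K=\GL(T_p\XX)\cong\GL_h(\Z_p)$, and let $\PP$ be the projective space of lines in $T_p\XX\otimes C$. We work with the v-stack $\cP=[\PP/K]$ over $\Spd C$. Drinfeld's space $\cH\subset\PP$ is the complement of the rational hyperplanes.

The Hodge--Tate filtration of $\XX$ is a point $x\in\PP(C)$ fixed by $\OO_F^\times\times K_r$. Since $\Gamma_F$ is connected, the smallest rational subspace containing the line $x$ is $T_p\Gamma_F\otimes\Q_p$, which has dimension $t$.

For a v-stack $Z$ over $\cP$, and $\mathcal F$ equal to $\Z/p^a$ or $\OO^+/p$, put
\[
R\Gamma(Z,\mathcal F)_x=\colim_cR\Gamma\bigl(Z\times_\cP[O_c/K_c],\mathcal F\bigr).
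\]
The goal of this section is to compute this complex for $Z=[\cH/K]$.

\subsection{Duality for $\OO^+/p$-modules}

We need the following results of Mann \cite[\S\S3.9--3.10]{Mann}, and their extension to classifying stacks by Hansen--Mann \cite[\S3]{HM}.

\begin{thm}\label{thm:6ff}
On small v-stacks $Z$ over $\Spd C$ there are six-functor formalisms $\mathcal D(Z)$ of solid almost $\OO^+/p$-modules and $\mathcal D(Z)^\varphi$ of $\varphi$-modules. They are compatible with the functor forgetting $\varphi$, and they have the following properties.
\begin{enumerate}
\item For an $\F_p$-local system $\lambda$, maps from the unit to $\lambda\otimes\OO^+/p$ in $\mathcal D(Z)$ almost compute $R\Gamma(Z,\lambda\otimes\OO^+/p)$.
\item The functor $-\otimes\OO^+/p$ from overconvergent \'etale complexes of $\F_p$-modules to $\mathcal D(Z)^\varphi$ is fully faithful. It is an equivalence on perfect objects.
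\item A smooth rigid space of dimension $e$ is cohomologically smooth, with dualizing complex $\OO^+/p\,(e)[2e]$. The classifying stack of a compact $p$-adic Lie group $Q$ is cohomologically smooth, with dualizing complex $\det(\Lie Q)\otimes\OO^+/p\,[\dim Q]$.
\end{enumerate}
\end{thm}

\subsection{The dual of Orlik's complex}

\begin{proposition}\label{prop:link}
Write $\mathcal L^q(\mathcal F)=H^q\bigl(R\Gamma([\cH/K],\mathcal F)_x\bigr)$.
\begin{enumerate}
\item As a representation of $\OO_F^\times\times K_r$, the group $\mathcal L^q(\F_p)$ has a finite filtration with graded pieces $\Ind_{P_I}^{K_r}\chi_I$, for the subsets $I\subset\{t,\dots,h-1\}$ with $d_I=q$.
\item The map $\mathcal L^q(\F_p)\otimes\OO_C/p\to\mathcal L^q(\OO^+/p)$ is an almost isomorphism.
\item The maps $\mathcal L^q(\Z/p^a)\to\mathcal L^q(\F_p)$ are surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a resolution.} For $I\subset\{1,\dots,h-1\}$, choose a flag of rational subspaces with dimensions $I$. Let $Q_I\subset K$ be its stabilizer. Let $L_I$ be its smallest member, or the whole space if $I=\emptyset$; it has dimension $n_1$. The map
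\[
\pi_I\colon[\PP(L_I)/Q_I]\to\cP
\]
is proper with profinite fibers. Its fiber over a point is the set of rational flags of type $I$ whose smallest member contains that point.

Let $j\colon[\cH/K]\to\cP$ be the inclusion, and let $\Lambda=\Z/p^a$. There is an exact sequence of overconvergent sheaves
\begin{equation}\label{eq:orlik}
0\to j_!\Lambda\to\Lambda\to\bigoplus_{|I|=1}\pi_{I*}\Lambda\to\bigoplus_{|I|=2}\pi_{I*}\Lambda\to\cdots.
\end{equation}
Exactness is clear over $\cH$. At any other point there is a smallest proper rational subspace $L$ containing it. The stalk of \eqref{eq:orlik} is then the augmented complex of locally constant cochains on the order complex of the proper rational subspaces containing $L$. This complex is a cone with vertex $L$, so the stalk is acyclic.

Let $U=[O_c/K_c]$. Applying $\RHom_U(-,\Lambda)$ to \eqref{eq:orlik} exhibits $R\Gamma([(O_c\cap\cH)/K_c],\Lambda)$ as the total cofiber of the cube
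\[
I\mapsto\RHom_U(\pi_{I*}\Lambda,\Lambda).
\]
The functor of Theorem \ref{thm:6ff}(2) commutes with $j_!$. It also commutes with $\pi_{I*}$, since over a strictly totally disconnected space both sides are given by locally constant functions on the fibers. So the $\OO^+/p$-cohomology is, almost, the total cofiber of the corresponding cube in $\mathcal D(U)$.

\emph{Step 2: the vertices of the cube.} The source and target of $\pi_I$ are cohomologically smooth. Hence $\pi_I^!$ of the unit is the ratio of their dualizing complexes. It is an invertible $\varphi$-module, so by Theorem \ref{thm:6ff}(2) it has the form $\lambda_I\otimes\OO^+/p\,[-m_I]$ for a rank one $\F_p$-local system $\lambda_I$. By Theorem \ref{thm:6ff}(3),
\[
m_I=2(h-n_1)+\dim K/Q_I=d_I+|I|,\qquad\lambda_I=\det(\Lie K/\Lie Q_I)^{-1}.
\]
Here we use that $\PP(L_I)$ is simply connected, so that $\lambda_I$ is a character of $Q_I$ and can be read off after forgetting $\varphi$.

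By adjunction and full faithfulness, the $I$th vertices of the cubes for $\F_p$ and for $\OO^+/p$ are
\[
R\Gamma(\pi_I^{-1}U,\lambda_I)[-m_I]\qquad\text{and}\qquad R\Gamma(\pi_I^{-1}U,\lambda_I\otimes\OO^+/p)[-m_I].
\]
The map between them is the evident one. As $c\to\infty$, the stacks $\pi_I^{-1}U$ have limit the profinite set $\pi_I^{-1}(x)$. So in the colimit the first vertex becomes the space of locally constant sections of $\lambda_I$ on $\pi_I^{-1}(x)$, in degree $m_I$. The second becomes its tensor product with $\OO_C/p$. This proves (2).

The set $\pi_I^{-1}(x)$ consists of the flags containing $T_p\Gamma_F$. It is empty unless $I\subset\{t,\dots,h-1\}$, in which case it is $K_r/P_I$. If $\mathrm{gr}_a$ are the graded pieces of such a flag, then $\Lie K/\Lie Q_I$ has graded pieces $\Hom(\mathrm{gr}_a,\mathrm{gr}_b)$ for $a<b$. Moreover, $\OO_F^\times$ acts on $\det T_p\Gamma_F$ by the norm. So the $I$th vertex is $\Ind_{P_I}^{K_r}\chi_I\,[-m_I]$.

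\emph{Step 3: degeneration.} Filter the total cofiber by adding the subsets $I$ one at a time, in an order refining inclusion. The $I$th graded piece is concentrated in degree $m_I-|I|=d_I$.

Adding a member to a flag increases the dimension of the flag variety by at least one, and does not increase $n_1$. Therefore $I'\subset I$ implies $d_{I'}\leq d_I$. The attaching map for the $I$th piece has source in degree $d_I+1$. It factors through the part built from the proper subsets of $I$, which has no cohomology above degree $d_I$. So it vanishes on cohomology, and (1) follows.

For $\Lambda=\Z/p^a$, each vertex is an iterated extension of copies of the vertex for $\F_p$. It is thus concentrated in degree $m_I$, and it surjects onto the vertex for $\F_p$. The same degeneration argument gives (3).
\end{proof}

\section{Two generic fibers of Lubin--Tate space}\label{sec:gaga}

Give $S^q$ its $p$-adic topology, and let
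\[
\cV^q=\Spd(S^q[1/p],S^q).
\]
This is a simplicial spatial diamond over $\Spd C$. The Tate module of $\cG$ and its Hodge--Tate filtration define a period map $\cV^\bullet\to\cP$.

Let $\LT$ be the usual generic fiber over $C$, an open ball. The open subset of $\cV^q$ where all the $u_i$ are topologically nilpotent is $G^q\times\LT$. Thus $\cV^\bullet$ contains the nerve of the action of $G$ on $\LT$. By the isomorphism between the Lubin--Tate and Drinfeld towers \cite[\S7]{SW}, the period map induces
\begin{equation}\label{eq:twotower}
[\LT/G]\cong[\cH/K].
\end{equation}
We first compute $R\Gamma(\cV^q,\OO^+/p)_x$, and then show that it almost agrees with $R\Gamma(G^q\times\LT,\OO^+/p)_x$.

\subsection{An algebraization}

The integral models of Harris--Taylor \cite[\S III.4]{HT} give a smooth affine $W(\kb)$-scheme carrying a one-dimensional $p$-divisible group of height $h$. It has a closed point at which the completed local ring, with its $p$-divisible group, is $(W(\kb)[[u_1,\dots,u_{h-1}]],\cG)$. Shrink this scheme so that it has \'etale coordinates, and let $\Spf T$ be the $p$-adic completion of its base change to $\OO_C$.

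We obtain maps $T\to S^q$ compatible with the period maps. They are not compatible with the simplicial structure. We use them only to check that certain maps are almost isomorphisms.

\begin{lemma}\label{lem:flat}
The ring $S^q/p$ is flat and relatively perfect over $T/p$, and over $A\otimes_k\OO_C/p$.
\end{lemma}

\begin{proof}
Write $\OO_C/p$ as the union of the Artinian rings $\Lambda=\OO_E/p$, for $E$ finite over $W(\kb)[1/p]$. The ring $S^q/p$ is the completion of a free module over the Noetherian ring $\Lambda[[u_1,\dots,u_{h-1}]]$, so it is flat over that ring. Hence it is flat over the models of $T/p$ and of $A\otimes_k\OO_C/p$ over $\Lambda$. Now pass to the colimit over $E$.

Each of the three rings is relatively perfect over the polynomial ring over $\OO_C/p$ on a system of local coordinates. This gives the second assertion.
\end{proof}

\subsection{The fiber of the period map}

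\begin{proposition}\label{prop:fiber}
There is an almost isomorphism $R\Gamma(\cV^q,\OO^+/p)_x\approx J\otimes_AS^q/p$, natural in $q$ and equivariant for $\OO_F^\times\times K_r$. There are also natural maps
\[
R\Gamma\bigl(\Spec(B_\infty^q\otimes_k\kb),\Z/p^a\bigr)\to R\Gamma(\cV^q,\Z/p^a)_x,
\]
which for $a=1$ are compatible with the maps from $\F_p$ to the structure sheaves.
\end{proposition}

\begin{proof}
The fiber $\cV^q_x=\cV^q\times_{\cP,x}\Spd C$ is the limit of the spatial diamonds $\cV^q\times_\cP[O_c/K_c]$, along \'etale maps. So $R\Gamma(\cV^q,\mathcal F)_x=R\Gamma(\cV^q_x,\mathcal F)$.

Let $\widetilde J^q$ be the $p$-adic completion of $W(J)\otimes_RS^q$. By Proposition \ref{prop:perfect}(2), it classifies isomorphisms $\cG\cong\XX$ over $\Spf S^q$. In particular, it is functorial in $q$. By Lemma \ref{lem:flat}, it is $p$-torsion-free, and $\widetilde J^q/p=J\otimes_AS^q/p$ is relatively perfect over $J\otimes_k\OO_C/p$. As $J$ is perfect, $\widetilde J^q$ is an integral perfectoid ring.

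Passing to Tate modules gives a map
\[
\Spd(\widetilde J^q[1/p],\widetilde J^q)\to\cV^q_x.
\]
Let $C'/C$ be complete and algebraically closed. By Scholze--Weinstein \cite[Theorem B]{SW}, $p$-divisible groups over $\OO_{C'}$ are equivalent to finite free $\Z_p$-modules equipped with a subspace of their base change to $C'$. The equivalence is given by the Tate module and its Hodge--Tate filtration. So our map is bijective on $(C',\OO_{C'})$-points.

Both sides are quasi-compact and separated, so they have the same canonical compactification \cite[Lemma 12.5 and Proposition 18.6]{ECD}. Hence they have the same $\Z/p^a$-cohomology and almost the same $\OO^+/p$-cohomology; compare \cite[\S4.4]{CS}.

The source is affinoid perfectoid, so its $\OO^+/p$-cohomology is almost $\widetilde J^q/p$. The maps on \'etale cohomology come from $B_\infty^q\otimes_k\kb\to\widetilde J^q/p$, followed by pullback from the special fiber of $\Spf\widetilde J^q$ to its generic fiber.
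\end{proof}

\subsection{Passing to the open ball}

By a vector bundle we now mean an \'etale-locally finite free $\OO^+/p$-module. We use the following theorem of Zavyalov \cite[Chapter 6]{Zav}.

\begin{thm}\label{thm:zav}
Let $\Spf T$ be an affine admissible formal $\OO_C$-scheme, and let $\cW$ be a vector bundle on its generic fiber. Then the cohomology groups of $\cW$ are almost finitely presented $T/p$-modules, and they almost vanish in large degrees.
\end{thm}

\begin{proposition}\label{prop:gaga}
Let $\cW$ be a vector bundle on $\cP$. The restriction map
\[
R\Gamma(\cV^q,\cW)\to R\Gamma(G^q\times\LT,\cW)
\]
is an almost isomorphism.
\end{proposition}

\begin{proof}
We first identify the target with the derived $(u_1,\dots,u_{h-1})$-completion of the source. That completion is $\RHom(\mathcal K,\cW)$, where
\[
\mathcal K=\bigotimes_{i=1}^{h-1}\bigl[\OO^+/p\to(\OO^+/p)[u_i^{-1}]\bigr]
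\]
is the stable Koszul complex of sheaves on $\cV^q$.

Where $u_i$ is topologically nilpotent, the stalk of $(\OO^+/p)[u_i^{-1}]$ is zero. At any other point, $u_i$ has absolute value $1$ at the rank one generalization, so the $i$th factor is almost zero. Thus $\mathcal K$ is almost the extension by zero of $\OO^+/p$ from $G^q\times\LT$. This gives the identification.

It remains to show that $R\Gamma(\cV^q,\cW)$ is almost derived complete. Let $Z$ be the generic fiber of $\Spf T$. Choose a pro-\'etale hypercover of $Z$ by affinoid perfectoid spaces, with rings of integral elements $T_n^+$, on which $\cW$ is free. By Lemma \ref{lem:flat}, the $p$-adic completion of $T_n^+\otimes_TS^q$ is integral perfectoid. So the pullback of the hypercover to $\cV^q$ is again affinoid perfectoid, and flatness gives
\[
H^i(\cV^q,\cW)\approx H^i(Z,\cW)\otimes_{T/p}S^q/p.
\]

Fix a rational $\varepsilon>0$. By Theorem \ref{thm:zav}, the right side receives a map from a finitely presented $S^q/p$-module, with kernel and cokernel killed by $p^\varepsilon$. A finitely presented module over the complete ring $S^q/p$ is derived complete. Derived completion has finite cohomological amplitude. Hence each cohomology group of the cone of the completion map is killed by $p^{n\varepsilon}$, for an integer $n$ independent of $\varepsilon$. So the cone is almost zero.
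\end{proof}

To localize at $x$, we twist by line bundles.

\begin{proposition}\label{prop:stalk}
Restriction and \eqref{eq:twotower} give an almost isomorphism
\[
\Tot R\Gamma(\cV^\bullet,\OO^+/p)_x\approx R\Gamma([\cH/K],\OO^+/p)_x.
\]
\end{proposition}

\begin{proof}
All the complexes involved lie in nonnegative degrees, so totalization commutes with the colimit over $c$. By descent along $\LT\to[\LT/G]$, it suffices to show for each $q$ that
\[
R\Gamma(\cV^q,\OO^+/p)_x\to R\Gamma(G^q\times\LT,\OO^+/p)_x
\]
is an almost isomorphism.

Choose linear forms $\ell_1,\dots,\ell_{h-1}$ vanishing at $x$ which extend to an $\OO_C$-basis of the integral linear forms. If $z$ is a local unimodular coordinate vector on $\PP$, then $O_c$ is the locus where all $|\ell_i(z)|\leq|p|^c$. Let $\mathcal J\subset\OO$ be the $\OO^+$-submodule generated by $1$ and the $p^{-c}\ell_i(z)$. It is invertible and $K_c$-equivariant. It has two properties:
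\begin{itemize}
\item on $O_c$ it equals $\OO^+$;
\item on the open set $O'$ where some $|\ell_i(z)|\geq|p|^{c-1}$, it contains $p^{-1}\OO^+$.
\end{itemize}

Let $Z$ be $\cV^q$ or $G^q\times\LT$. For a $K_c$-stable open $O\subset\PP$, write $Z_O=Z\times_\cP[O/K_c]$. Put
\[
\Phi(Z)=\colim_nR\Gamma(Z_\PP,\mathcal J^n/p).
\]
Apply Proposition \ref{prop:gaga} to the pushforward of $\mathcal J^n/p$ along the finite \'etale map $[\PP/K_c]\to\cP$. It shows that $\Phi(\cV^q)\approx\Phi(G^q\times\LT)$.

The transition maps $\mathcal J^n/p\to\mathcal J^{n+1}/p$ vanish over $O'$, and $\PP=O_{c-1}\cup O'$. By Mayer--Vietoris, $\Phi(Z)$ is unchanged if we replace $Z_\PP$ by $Z_{O_{c-1}}$. The restriction map therefore factors, naturally in $Z$, as
\[
R\Gamma(Z_{O_{c-1}},\OO^+/p)\to\Phi(Z)\to R\Gamma(Z_{O_c},\OO^+/p).
\]
Consider the cones of the comparison maps between the two choices of $Z$. The transition map from stage $c-1$ to stage $c$ factors through an almost zero complex. So their colimit is almost zero.
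\end{proof}

\section{The cohomology of the Igusa tower}\label{sec:algebra}

We now combine the previous three sections.

\begin{proof}[Proof of Theorem \ref{thm:E}]
Propositions \ref{prop:fiber}, \ref{prop:stalk} and \ref{prop:link}(2) give
\[
H^s(J\otimes_AS^\bullet/p)\approx\mathcal L^s(\F_p)\otimes\OO_C/p.
\]
The right side is countable by Proposition \ref{prop:link}(1). Lemma \ref{lem:baire} then gives a $K_r$-equivariant almost isomorphism
\begin{equation}\label{eq:key}
H^s(G,J)\otimes_k\OO_C/p\approx\mathcal L^s(\F_p)\otimes\OO_C/p.
\end{equation}

Let $K'\subset K_r$ be an open subgroup. The $K'$-invariants of $\mathcal L^s(\F_p)$ are finite, again by Proposition \ref{prop:link}(1). By \eqref{eq:key}, the $K'$-invariants of $H^s(G,J)$ are finite-dimensional. The action of $K_r$ on $H^s(G,J)$ is smooth, and it commutes with the absolute Frobenius $\varphi$. Moreover, $\varphi$ is bijective, because each $J^q$ is perfect.

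So $H^s(G,J\otimes_k\kb)$ is a union of finite-dimensional $\kb$-vector spaces on which $\varphi$ is a semilinear bijection. By Lang's theorem, $\varphi-1$ is surjective on it, and the $\varphi$-fixed vectors give an $\F_p$-structure. Perfection does not change \'etale cohomology. The Artin--Schreier sequence therefore gives
\begin{equation}\label{eq:lang}
H^s(X,\F_p)\otimes\kb\cong H^s(G,J\otimes_k\kb).
\end{equation}
This is the first assertion.

For the second, consider the composite
\[
R\Gamma(X,\Z/p^a)\to\Tot R\Gamma(\cV^\bullet,\Z/p^a)_x\to R\Gamma([\cH/K],\Z/p^a)_x.
\]
The first map comes from Proposition \ref{prop:fiber} and the second is restriction. Let $a=1$. After tensoring with $\OO_C/p$, the composite becomes \eqref{eq:key}, under the identification \eqref{eq:lang}. A map of $\F_p$-vector spaces which becomes an almost isomorphism over $\OO_C/p$ is an isomorphism. The case of general $a$ follows by d\'evissage.
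\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The filtration comes from Theorem \ref{thm:E} and Proposition \ref{prop:link}(1). By Proposition \ref{prop:link}(3), all Bockstein maps vanish. So $H^q(X,\Z/p^a)$ is flat over $\Z/p^a$, and these groups form a surjective system whose limit $H^q(X,\Z_p)$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Extend scalars to $\kb$ throughout. The \v Cech nerve of $B_\infty^q\to J^q$ has terms $\OO(N^a)\otimes J^q$. By faithfully flat descent, its totalization is $B_\infty^q$. It receives one map from the cobar complex $\OO(N^\bullet)$, which classifies the torsor. It receives another from the constant cosimplicial object $R\Gamma(\Spec B_\infty^q,\F_p)$.

Multiplying these maps and totalizing in $q$ gives a map of cosimplicial objects
\[
\OO(N^a)\otimes R\Gamma(X,\F_p)\to\OO(N^a)\otimes R\Gamma(G,J).
\]
It is an equivalence for each $a$, by \eqref{eq:lang}. Totalizing in $a$, we get
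\[
R\Gamma(N,\kb)\otimes R\Gamma(X,\F_p)\simeq R\Gamma(G,B_\infty).
\]
This equivalence is multiplicative and $H$-equivariant. Now apply Lemma \ref{lem:N}.
\end{proof}

\section{The $K(t)$-localization of the $K(h)$-local sphere}\label{sec:topology}

We lift the proof of Theorem \ref{thm:D} to spectra. Actions of $H$ are smooth actions on $K(t)$-local spectra, in the sense of \cite[Appendix A]{BMRSSWZ}. For an $E_t$-module $M$ we write $\overline M=M\otimes_{E_t}K(t)$. This operation commutes with limits, and it detects equivalences between $K(t)$-local modules.

\subsection{The spectral Igusa tower}

Let $E^q=C(\G_h^q,E_h)$ be the $K(h)$-local \v Cech nerve of $\SS_{K(h)}\to E_h$. This map is descendable, by the Hopkins--Ravenel theorem \cite[Theorem 4.18]{Mathew}. So every exact functor preserves the totalization of $E^\bullet$. In particular,
\[
L_{K(t)}\SS_{K(h)}\simeq\Tot L_{K(t)}E^\bullet.
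\]

Following Torii \cite{Torii}, put $\B_0^q=L_{K(t)}(E_t\otimes E^q)$. By Landweber exactness this ring is even periodic, and $I_t$ is generated by a regular sequence on it. The quotient $\pi_0\B_0^q/I_t$ classifies isomorphisms between $\Gamma_t$ and the connected part of $\cG$.

\'Etale algebras over this quotient lift uniquely to $K(t)$-local $\B_0^q$-algebras. Let $\B^q$ be the $K(t)$-localization of the ind-\'etale extension which trivializes the \'etale part of $\cG$. Then
\[
\pi_0\B^q/I_t=B_\infty\otimes_AC(\G_h^q,A)\otimes_{\F_p}\kb.
\]
By Galois descent for $k/\F_p$, this cosimplicial ring has the same coherent and \'etale cohomology as $B_\infty^\bullet\otimes_k\kb$. We use it as our model for $X$.

Let $\mathbb{C}^q$ be the $K(t)$-localization of the \'etale hypercohomology of $\Spec(\pi_0\B^q/I_t)$ with constant coefficients $E_t$. We define
\[
C^*(X;E_t)=\Tot\mathbb{C}^\bullet.
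\]
The lifts of \'etale algebras form a hypersheaf of $K(t)$-local $E_t$-algebras with global sections $\B^q$. So there are natural maps $\mathbb{C}^q\to\B^q$.

Next let $\mathbb{N}^a=L_{K(t)}\colim_mE_t^{(BA_m)^a}$, so that $Y=\Tot\mathbb{N}^\bullet$. This is the completed ring of functions on the $a$th power of the spectral group scheme $\Hom(V\otimes\Q_p/\Z_p,\cG^Q)$, where $\cG^Q$ is the Quillen $p$-divisible group of $E_t$.

Over $\B^q$, the oriented $p$-divisible group pulled back from $E^q$ has a connected-\'etale sequence. Its connected part is the Quillen $p$-divisible group of $\B^q$ \cite[\S2.5]{Lurie}, which is pulled back from $E_t$. Its \'etale part has been trivialized. The splittings therefore form a torsor under the group scheme just described.

Let $\mathbb{J}^q$ be the $K(t)$-localized ring of functions on this torsor, and let $\mathbb{J}^{q,\bullet}$ be the $K(t)$-local \v Cech nerve of $\B^q\to\mathbb{J}^q$. The torsor gives a map of cosimplicial rings $\mathbb{N}^\bullet\to\mathbb{J}^{q,\bullet}$, natural in $q$. We have equivalences
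\begin{equation}\label{eq:torsor}
\mathbb{N}^a\hot_{E_t}\mathbb{J}^q\simeq\mathbb{J}^{q,a},\qquad\B^q\simeq\Tot_a\mathbb{J}^{q,a}.
\end{equation}
Both can be checked modulo $I_t$, where they express that $J$ is an $N$-torsor over $B_\infty$.

\begin{lemma}\label{lem:tot}
Let $M^\bullet$ be one of $\B^\bullet$, $\mathbb{J}^\bullet$, $\mathbb{C}^\bullet$ and $\mathbb{N}^\bullet$. For every $E_t$-module $Z$, the map
\[
(\Tot M^\bullet)\hot_{E_t}Z\to\Tot(M^\bullet\hot_{E_t}Z)
\]
is an equivalence.
\end{lemma}

\begin{proof}
The module $\overline Z$ is a sum of shifts of $K(t)$. So it suffices to show that the totalization of $\overline M^\bullet$ commutes with sums of shifts.

In the four cases, this totalization is computed by a spectral sequence whose $E_2$-term is $K(t)_*$ tensored with $H^*(G,B_\infty)$, $H^*(G,J)$, $H^*(X,\F_p)$ or $H^*(N,k)$, respectively. For $\mathbb{C}^\bullet$ we use here that affine $\F_p$-schemes have $p$-cohomological dimension at most one, so that the hypercohomology spectral sequences converge.

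These $E_2$-terms commute with sums. They vanish in large cohomological degrees, by Theorems \ref{thm:B}, \ref{thm:D} and \ref{thm:E} and Lemma \ref{lem:N}. The claim follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
\emph{Step 1: descent.} Put $\mathbb{T}=\Tot\B^\bullet$. After smashing with a generalized Moore spectrum of type $t$, the map $L_{K(t)}E^q\to\B^q$ is an ind-\'etale $H$-Galois extension on homotopy groups. Therefore $(\B^q)^{hH}\simeq L_{K(t)}E^q$.

By Lemma \ref{lem:tot}, totalization in $q$ commutes with taking locally constant functions on powers of $H$. So $\mathbb{T}$ inherits a smooth $H$-action, as do $Y$ and $C^*(X;E_t)$. Interchanging the two totalizations gives
\[
\mathbb{T}^{hH}\simeq\Tot L_{K(t)}E^\bullet\simeq L_{K(t)}\SS_{K(h)}.
\]

\emph{Step 2: the tensor product.} The composite $\mathbb{C}^q\to\B^q\to\mathbb{J}^q$ induces a map $C^*(X;E_t)\to\Tot\mathbb{J}^\bullet$. Modulo $I_t$, it is given on $E_2$-terms by the isomorphism \eqref{eq:lang}. So it is an equivalence.

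Now consider the map of bicosimplicial rings
\[
\mathbb{N}^a\hot_{E_t}\mathbb{C}^q\to\mathbb{J}^{q,a}.
\]
By \eqref{eq:torsor} and Lemma \ref{lem:tot}, it becomes an equivalence for each $a$ after totalizing in $q$. Totalize in $a$ and use Lemma \ref{lem:tot} again. We obtain an equivalence of $\mathbb{E}_\infty$-rings
\[
Y\hot_{E_t}C^*(X;E_t)\simeq\mathbb{T}.
\]
All the constructions above are natural in the $E_t$-algebra structure and in the trivialization of the \'etale part, including in profinite families. So this equivalence is $H$-equivariant. Together with Step 1, it proves the first assertion.

\emph{Step 3: homotopy groups.} By Lemma \ref{lem:N}, the spectral sequence of the totalization $Y$ has
\[
E_2^{b,*}=\Lambda^b\bigl(\Lie(\Gamma_t^{\mathrm{un}})^\vee\otimes V\bigr)\otimes_{\pi_0E_t}\pi_*E_t.
\]
This is torsion-free, and a scalar $z\in\Z_p^\times\subset K_r$ acts on it by $z^b$. So all differentials vanish, and $Y$ is a finite free $E_t$-module.

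For the other factor, consider the Atiyah--Hirzebruch spectral sequence for the $p$-completed $E_t$-cochains of $X$. By Theorem \ref{thm:B}, its $E_2$-term is the $p$-completion of $H^*(X,\Z_p)\otimes\pi_*E_t$. This is torsion-free and lies in finitely many cohomological degrees. The differentials are torsion, because the $k$-invariants of a spectrum with homotopy in a bounded range have finite order \cite{Arlettaz}. So they vanish.

Finally, $K(t)$-localization of an $E_t$-module is derived $I_t$-completion. On the graded pieces just described it agrees with ordinary completion, since $I_t$ is generated by a sequence which is regular on them. Tensoring the two filtrations gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By descendability, $K(t)\otimes\SS_{K(h)}\simeq\Tot\overline{\B}_0^\bullet$. So $M^s$ is the $s$th cohomology group of $\pi_0\B_0^\bullet/I_t$. The ring $\pi_0\B^q/I_t$ is a $K_r$-Galois extension of $\pi_0\B_0^q/I_t$. Hence $M^*$ is the continuous hypercohomology of $K_r$ acting on $R\Gamma(G,B_\infty\otimes_k\kb)$.

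Filter this complex using Theorems \ref{thm:D} and \ref{thm:B}. The graded pieces are
\[
\Ind_{P_I}^{K_r}\bigl(\Lambda^b(\Lie\Gamma_t^\vee\otimes V)\otimes\chi_I\bigr)[-b-d_I].
\]
Now apply Shapiro's lemma.
\end{proof}

\subsection{Examples}\label{ssec:examples}

\begin{example}[Coheight one]
Let $t=h-1$. The two subsets $\emptyset$ and $\{t\}$ have $d_I=0$ and $d_I=h$. So $X$ is a $p$-adic homology $h$-sphere. This agrees with the calculation for the completed tower in \cite{BMRSSWZ}, where the class in degree $h$ is the Heyer--Jacquet module.

The factor $Y$, of rank $2^{h-2}$, is invisible on the completed tower. The group $K_1=\Z_p^\times$ acts on $\Lambda^b$ with weight $b$, for $0\leq b\leq h-2$. So $Y$ has nontrivial classes invariant under $\mu_{p-1}$ exactly when $p\leq h-1$. This is the range in which, according to \cite{BMRSSWZ}, preliminary machine calculations indicate that completion changes the cohomology.
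\end{example}

\begin{example}[Height one]
Let $t=1$. Then $\Gamma_t^\vee$ is \'etale, so $Y=E_1$. At every prime and height, $L_{K(1)}\SS_{K(h)}$ is therefore obtained by taking fixed points on the $p$-adic $K$-theory of $X$. The cohomology of $X$ is built from $2^{h-1}$ induced representations.

For $h=p=2$, the fixed points for $K_1$ amount to dividing a homology $2$-sphere by $\Z_2^\times=\{\pm1\}\times\Z_2$. This explains the shape of the answer in \cite{BGH}. There the two spheres and two Moore spectra are the summands of the $K(1)$-local cochains on $\mathbb{RP}^2\times S^1$.
\end{example}

\begin{example}[The extreme terms]
In every coheight, the smallest positive value of $d_I$ is $h$, attained at $I=\{h-1\}$. So in cohomological degrees below $h$, only $Y$ and $\GL_r(\Z_p)$ contribute.

At the other end, $I=\{t,\dots,h-1\}$ has $d_I=r(t+1)+\binom r2$, and $P_I$ is a Borel subgroup. Adding to $d_I$ the top exterior degree and the dimensions of $P_I$ and $\overline{\G}_t$ gives
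\[
r(t+1)+\binom r2+r(t-1)+\binom{r+1}2+t^2=h^2,
\]
which is the dimension of the Morava stabilizer group $\G_h$.
\end{example}

\end{document}
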